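# All-Hops Walks and Division-Free Determinants in Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vassilevska Williams, Xi, Xu and Zwick compute the lightest $s$–$t$ path with at most $h$ hops, for all $h<n$, in $\widetilde O(Mn^\omega)$ time, in graphs with weights in $\{-M,\dots,M\}$ and no negative cycles. Their algorithm relies on hitting simple paths with random vertices. We replace the hitting sets by linear recurrences and obtain the same time for walks with *exactly* $h$ hops in arbitrary directed graphs.

The same method closes several long-standing gaps in algebraic complexity. Over every commutative ring, the determinant, adjugate and characteristic polynomial have division-free circuits of size $O(n^\omega)$ and depth $O(\log^2 n)$. Here $\omega>2$ is any feasible matrix multiplication exponent. The characteristic polynomial of a matrix of $\beta$-bit integers can be found in $\widetilde O(n^\omega\beta)$ bit operations. The determinant of a polynomial matrix with degrees $d_1,\dots,d_r$ in a fixed number $r$ of variables can be found in $\widetilde O((n^\omega+n^r)d_1\cdots d_r)$ field operations. The circuits are deterministic, and the other algorithms are Monte Carlo.

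## 1 Introduction

Consider a directed graph on $n$ vertices with integer weights in $\{-M,\dots,M\}$. Write $d_h(s,t)$ for the least weight of a walk from $s$ to $t$ with exactly $h$ edges, or *hops*, and $d_{\le h}(s,t)$ for the least weight with at most $h$ hops. The *all-hops* problem asks for these values for every $h\le n$. On dense graphs, Bellman–Ford takes cubic time.

Vassilevska Williams, Xi, Xu and Zwick [VXXZ24] compute all the values $d_{\le h}(s,t)$ in $\widetilde O(Mn^\omega)$ time when there are no negative cycles. At scale $K$ they keep about $n/K$ sampled vertices and about $K$ distances for each sampled pair. Each distance is encoded as a polynomial of degree about $KM$. The table therefore has size about $Mn^2$ at every scale, and each table yields the next.

This works because a random sample hits every long segment of a simple path. A walk attaining $d_h(s,t)$ may circle among very few vertices. For this reason, [VXXZ24] raise the possibility that the two versions have different complexities in graphs with cycles.

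A similar difficulty has a long history in algebra. The sequence $(A^h)_{st}$ sums over the walks from $s$ to $t$, and its first $2n$ terms typically determine the characteristic polynomial of $A$. If $A$ has integer or polynomial entries, the length of the $h$-th term grows linearly with $h$. The same growth appears when divisions are removed from a determinant algorithm by expanding into power series [Str73]. Carrying the full length throughout costs about $n^{\omega+1}$. The best improvement we know of is due to Kaltofen and Villard [KV04], and it leaves a polynomial gap to $n^\omega$.

We show that the shrinking tables of [VXXZ24] do not need simple paths. A suitable $(n/K)\times(n/K)$ projection of the powers of $A$ satisfies a matrix recurrence of order $O(K)$, so its first $O(K)$ terms determine all the others. The coefficients of this recurrence are far too long to write down. We compute them only to the precision of the next terms, recover those terms exactly, and discard the recurrence. We then shrink the projection and repeat. Full precision is needed only when the matrices have become small.

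### 1.1 Our results

Throughout, $\omega>2$ is any feasible exponent for matrix multiplication, as defined in Section 2.

**Division-Free Determinants.** Our main result is that neither divisions nor large depth are needed to compute determinants in matrix multiplication time.

**Theorem 1.1.** *Over any commutative ring, the characteristic polynomial, determinant and adjugate of an $n\times n$ matrix are computed by explicit $\{+,-,\times\}$-circuits of size $O(n^\omega)$ and depth $O(\log^2 n)$.*

With no restriction on depth, the bound of [KV04] is $n^{3.2+o(1)}$ using classical matrix multiplication, and $O(n^{2.698})$ using the fast algorithms known at the time. In terms of square matrix products, its exponent is $\omega+1/((\omega-1)^2+1)$. Theorem 1.1 gives $O(n^3)$ already with classical matrix multiplication.

The exponent is optimal. Differentiating a determinant circuit gives an adjugate circuit of proportional size [BS83], and the adjugate of
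$$\begin{pmatrix}I&-X&0\\0&I&-Y\\0&0&I\end{pmatrix}$$
contains $XY$. Hence, over every field, the division-free exponent of the determinant equals the exponent of matrix multiplication. The theorem also inverts a matrix over any field *deterministically*, with $O(n^\omega)$ work and $O(\log^2 n)$ arithmetic depth.

**Determinants of Polynomial Matrices.** In several variables, the determinant costs essentially one matrix product plus the size of the dense output.

**Theorem 1.2.** *Fix $r\ge1$, and let $\mathbb F$ be a finite field or a field of characteristic zero. Let $B$ be an $n\times n$ matrix over $\mathbb F[x_1,\dots,x_r]$ of degree at most $d_i$ in $x_i$, where $d_i\ge1$. Then $\det B$ can be computed with high probability in $\widetilde O((n^\omega+n^r)\,d_1\cdots d_r)$ field operations.*

The case $r=1$ is known [Sto03, LNZ17]. Evaluating the other variables extends it only to $\widetilde O(n^{\omega+r-1}d_1\cdots d_r)$. For $r=2$, Theorem 1.2 gives the characteristic polynomial of a degree-$d$ matrix over $\mathbb F[y]$ in $\widetilde O(n^\omega d)$ operations. For $r\ge3$, it is nearly linear in the size of the dense output.

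**Characteristic Polynomials of Integer Matrices.** Storjohann [Sto05] reached matrix multiplication time for the integer determinant. For the characteristic polynomial, the best previous algorithm we know of is again that of [KV04], which is Monte Carlo and has the exponents above.

**Theorem 1.3.** *The characteristic polynomial of an $n\times n$ matrix of $\beta$-bit integers can be computed with high probability in $\widetilde O(n^\omega\beta)$ bit operations.*

**Single-Pair All-Hops Distances.** For a single pair, the "exactly $h$" problem can be solved in the time that [VXXZ24] obtain for "at most $h$". Negative cycles are allowed, and we find every attainable weight.

**Theorem 1.4.** *Fix $k\ge1$. Given an $n$-vertex directed graph with weight functions $w_1,\dots,w_k:E\to\{-M,\dots,M\}$, vertices $s,t$, and $H\ge n$, the set*
$$\{(|P|,w_1(P),\dots,w_k(P)) : P\text{ is an $s$–$t$ walk with }|P|\le H\}$$
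*can be computed with high probability in $\widetilde O(M^k(n^\omega+H^{k+1}))$ time. In particular, $d_h(s,t)$ and $d_{\le h}(s,t)$ can be computed for all $h\le n$ in $\widetilde O(Mn^\omega)$ time.*

For constant $M$, any polynomial improvement over matrix multiplication time would carry over to triangle detection [VXXZ24, Appendix A]. Our appendix gives one more application.

**Corollary 1.5.** *Let an $n$-vertex undirected graph have red and blue edges with weights in $\{0,\dots,M\}$. With high probability, in $\widetilde O(Mn^\omega)$ time, one can list all pairs $(j,c)$ such that some perfect matching has exactly $j$ red edges and weight exactly $c$.*

### 1.2 Related results

Kociumaka and Polak [KP23] derived the optimality of Bellman–Ford for hop-bounded paths from the APSP and Min-Plus Convolution hypotheses. Alman and Vassilevska Williams [AV26] have since refuted both hypotheses, with running times that are far from matrix multiplication time. Ashvinkumar [Ash26] gives a near-linear *approximation* algorithm for the more general restricted shortest path problem. The algebraic approach to exact matching is classical (see [CGM92]), and Sato and Yamaguchi [SY25] treat the unweighted case in matrix multiplication time.

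Over a field, with divisions and branching, the characteristic polynomial takes $O(n^\omega)$ operations [KG85, NP21]. Depth $O(\log^2 n)$ was obtained by Csanky [Csa76] in characteristic zero and by Berkowitz [Ber84] over all commutative rings, at size about $n^{\omega+1}$. In characteristic zero, the size was lowered to about $n^{\omega+1/2}$ [PS78] and then slightly further [GP89]. Kaltofen and Pan [KP91] achieve nearly optimal work using randomness and divisions.

Most of our ingredients have earlier sources:

- Block projections are due to Coppersmith [Cop94]. The generic order of their recurrences is determined in [Vil97, KV04], and Lemma 4.1 is a version for polynomial matrices.
- Deforming a fixed matrix whose Hankel matrices are unimodular is Kaltofen's idea [Kal92]. Both [Kal92] and [KV04] exploit the short entries of early powers, using one block size and baby steps and giant steps.
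- Lemma 3.1 is a block form of Pan's structured Newton iteration [Pan92]. Lemma 4.2 is a form of matrix fraction reconstruction (see [GJV03]).
- Recovering the characteristic polynomial from the minimal polynomial by Hensel lifting is due to Storjohann, as described in [KV04].

Our contribution is the recursion through decreasing block sizes and increasing precisions, modeled on the nested samples of [VXXZ24].

## 2 Preliminaries

Rings have an identity. Circuits have fan-in two, and logarithms are to base two.

We call $\omega\in(2,3]$ *feasible* for a commutative ring $R$ if, for some $q\ge2$, a bilinear algorithm over $R$ multiplies $q\times q$ matrices with at most $q^\omega$ products. Recursion then multiplies $n\times n$ matrices in size $O(n^\omega)$ and depth $O(\log n)$. The values $3$ and $\log 7$ are feasible for every ring. Over a field, every number in this range above the matrix multiplication exponent is feasible. This includes $2.372$ [WXXZ24] and, in characteristic zero, every $\omega>9/4$ according to the preprint [OAI26]. In statements about integers and graphs, $\omega$ is feasible for $\mathbb Q$. The same bilinear algorithm then works modulo every sufficiently large prime.

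The notation $\widetilde O$ hides factors polylogarithmic in the parameters of a bound, and in $|\mathbb F|$ when $\mathbb F$ is finite. *With high probability* (w.h.p.) means with error at most $n^{-c}$, for any desired constant $c$. We use the Schwartz–Zippel lemma: a nonzero polynomial of total degree $D$ over a field vanishes with probability at most $D/|\Sigma|$ when its arguments are drawn independently and uniformly from a finite set $\Sigma$.

The following results are used without proof.

**Lemma 2.1** ([CK91]). *Over any ring, not necessarily commutative, polynomials of degree less than $N$ can be multiplied by a bilinear circuit of depth $O(\log N)$, with $O(N\log N)$ multiplications and $O(N\log N\log\log N)$ additions and subtractions.*

A *$(b,L)$-step* is a sum or product of two matrices over $R[x,z]$ that have $O(b)$ rows and columns and degree $O(L)$ in each variable. By Kronecker substitution and Lemma 2.1, it has size $O(b^\omega L^2\log^2 L)$ and depth $O(\log(bL))$.

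**Lemma 2.2** ([BS83, KS91]). *If a polynomial has a division-free circuit of size $s$ and depth $d$, then all its first partial derivatives together have one of size $O(s)$ and depth $O(d)$.*

**Lemma 2.3** ([LNZ17, GSSV12]). *Given a nonsingular $b\times b$ matrix over $\mathbb F[x]$ of degree at most $K$, its determinant and a reduced basis of its column module can be computed deterministically in $\widetilde O(b^\omega K)$ operations.*

We use one property of a reduced basis: a module element of degree at most $k$ is an $\mathbb F[x]$-combination of the basis vectors of degree at most $k$.

**Lemma 2.4** (see [GG13]).

1. *Multiplication, Taylor shifts, and evaluation and interpolation on grids take nearly linear time for dense polynomials in a fixed number of variables. So do univariate gcds, reduction of an integer modulo many primes, and Chinese remaindering.*
2. *Over a finite field or a field of characteristic zero, the squarefree decomposition of a univariate polynomial of degree $N$ takes $\widetilde O(N)$ operations.*
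3. *(Hensel lifting.) Let $\pi$ be $t\in\mathbb F[t]$ or a prime $p\in\mathbb Z$. Let a monic polynomial of degree $N$ be given modulo $\pi^L$. A factorization modulo $\pi$ into pairwise coprime monic factors lifts uniquely to monic factors modulo $\pi^L$. Computing the lift takes $\widetilde O(NL)$ field operations or $\widetilde O(NL\log p)$ bit operations, respectively.*

## 3 Division-Free Determinants

We begin with the main theorem, where the recursion takes its simplest form.

**Theorem 1.1 (restated).** *Over any commutative ring, the characteristic polynomial, determinant and adjugate of an $n\times n$ matrix are computed by explicit $\{+,-,\times\}$-circuits of size $O(n^\omega)$ and depth $O(\log^2 n)$.*

Let $R$ be the ring, and put $\Lambda_L=R[z]/(z^L)$. Since $z$ is nilpotent, a square matrix over $\Lambda_L$ is invertible whenever its value at $z=0$ is.

**Lemma 3.1.** *Let $2\le K\le L$. Let $T$ be a $K\times K$ block Toeplitz matrix with $b\times b$ blocks over $\Lambda_L$, whose value $T(0)$ at $z=0$ is a fixed permutation matrix. Given the $2K-1$ blocks that define $T$, and a matrix $Y\in\Lambda_L^{Kb\times b}$, we can compute $T^{-1}Y$ with $O(\log L)$ many $(b,L)$-steps.*

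*Proof.* Let $Z$ be the block down-shift, so that $Z^K=0$, and let $\Gamma$ be the cyclic block down-shift. Because $T$ is block Toeplitz, $\Gamma T-TZ$ vanishes outside its first block row and last block column. From these we read off a factorization
$$\Gamma T-TZ=G_1G_2,$$
where $G_1$ is $Kb\times2b$ and $G_2$ is $2b\times Kb$. Multiplying on both sides by $T^{-1}$ gives
$$T^{-1}\Gamma-ZT^{-1}=(T^{-1}G_1)(G_2T^{-1}).$$

For $P$ and $Q$ of the same shapes as $G_1$ and $G_2$, define
$$\Phi(P,Q)=\sum_{i=0}^{K-1}Z^iPQ\,\Gamma^{-i-1}.$$
For every $X$, the sum $\sum_{i<K} Z^i(X\Gamma-ZX)\Gamma^{-i-1}$ telescopes to $X$. Therefore $T^{-1}=\Phi(T^{-1}G_1,G_2T^{-1})$.

The matrix $\Phi(P,Q)$ is the product of $[P,ZP,\dots,Z^{K-1}P]$ and the matrix with block rows $Q\Gamma^{-1},\dots,Q\Gamma^{-K}$. Both factors are block Toeplitz. Multiplying a block Toeplitz matrix by a block vector, on either side, amounts to one product of matrix polynomials in $x$. We can thus apply $T$ or $\Phi(P,Q)$ to a block vector in $O(1)$ steps, without forming either matrix.

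Suppose that $P\equiv T^{-1}G_1$ and $Q\equiv G_2T^{-1}$ modulo $z^k$. For $k=1$, take $P=T(0)^{-1}G_1$ and $Q=G_2T(0)^{-1}$, which only permutes wires. Then $X=\Phi(P,Q)$ agrees with $T^{-1}$ modulo $z^k$. The matrix $X'=2X-XTX$ satisfies
$$T^{-1}-X'=(T^{-1}-X)\,T\,(T^{-1}-X)\equiv0\pmod{z^{2k}}.$$
So $P'=X'G_1$ and $Q'=G_2X'$ are correct modulo $z^{2k}$, and they take $O(1)$ steps to compute. After $\lceil\log L\rceil$ rounds, we output $\Phi(P,Q)Y$. ∎

Let $A$ be the input matrix. Padding it with zeros multiplies its characteristic polynomial by a power of $x$, so assume that $n\ge2$ is a power of two. Let $e_0,\dots,e_{n-1}$ be the standard basis, and let $C$ be the cyclic shift $Ce_i=e_{(i+1)\bmod n}$. Put
$$B=C+z(A-C).$$
At $z=1$ this is $A$, and at $z=0$ it is a Hamiltonian cycle. Our sample at scale $K$ consists of every $K$-th vertex of the cycle.

Formally, for a power of two $K$ with $2\le K\le n$, let
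$$b=n/K,\qquad J_K=[e_0,e_K,\dots,e_{n-K}],\qquad S_i^{(K)}=J_K^{\top}B^iJ_K\in R[z]^{b\times b}.$$
The *table at scale $K$* is the list $S^{(K)}_0,\dots,S^{(K)}_{2K-1}$. Note that $S_i^{(K)}$ has degree at most $i$ in $z$. Also, $S_i^{(K')}$ is a submatrix of $S_i^{(K)}$ whenever $K'\ge K$.

**Claim 3.2.** *Let $L\ge2K$. There are unique $F_0,\dots,F_{K-1}\in\Lambda_L^{b\times b}$ such that*
$$B^KJ_K=\sum_{j=0}^{K-1}B^jJ_KF_j\qquad\text{over }\Lambda_L.\tag{1}$$
*Given the table at scale $K$, we can compute these matrices, and also the exact polynomial matrices $S_0^{(K)},\dots,S_{L-1}^{(K)}$, with $O(\log L)$ many $(b,L)$-steps.*

*Proof.* Write $J=J_K$ and $S_i=S_i^{(K)}$. Let $\mathcal K=[J,BJ,\dots,B^{K-1}J]$, and let $\mathcal O$ have block rows $J^\top,J^\top B,\dots,J^\top B^{K-1}$. Both are $n\times n$. At $z=0$, the columns of $\mathcal K$ are the vectors $e_{aK+i}$, and the rows of $\mathcal O$ are the vectors $e_{(aK-i)\bmod n}^\top$, for $0\le a<b$ and $0\le i<K$. Both are therefore permutation matrices at $z=0$. In particular, $\mathcal K$ is invertible over $\Lambda_L$, which proves existence and uniqueness in (1).

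Multiplying (1) on the left by $J^\top B^i$ gives
$$S_{i+K}=\sum_{j=0}^{K-1}S_{i+j}F_j\qquad\text{over }\Lambda_L,\text{ for all }i\ge0.\tag{2}$$
The equations with $i<K$ involve only the given table. They form a linear system for the $F_j$ with matrix $[S_{i+j}]_{0\le i,j<K}=\mathcal O\mathcal K$. At $z=0$ this is a permutation matrix independent of $A$. Reversing its block rows makes it block Toeplitz, so Lemma 3.1 yields the $F_j$.

Now let $S(x)=\sum_{i\ge0}S_ix^i$ and $D(x)=I-\sum_jF_jx^{K-j}$. By (2), the product $N(x)=S(x)D(x)$ over $\Lambda_L$ has degree less than $K$ in $x$. We obtain it from the table in one step. Since $D(0)=I$, the iteration $X\mapsto2X-XDX$, started at $X=I$, computes $D^{-1}$ modulo $x^L$ in $O(\log L)$ steps.

The product $ND^{-1}$ gives $S_i$ modulo $z^L$ for all $i<L$. As $\deg_zS_i\le i<L$, these residues are the exact values. ∎

*Proof of Theorem 1.1.* Let $\gamma=(\omega-2)/4$. We use the scales $2^{k_0},2^{k_1},\dots,n$, where
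$$k_0=1,\qquad k_{j+1}=\min\{\log n,\lceil(1+\gamma)k_j\rceil\}.$$

The table at scale $2$ comes from $I,B,B^2,B^3$, in size $O(n^\omega)$ and depth $O(\log n)$. To pass from a scale $K$ to the next scale $K'$, apply Claim 3.2 with $L=2K'$ and take submatrices. Since $K'\le2K^{1+\gamma}$, this has size
$$O\big((n/K)^\omega K^{2+2\gamma}\log^3K\big)=O\big(n^\omega K^{-2\gamma}\log^3K\big)$$
and depth $O(\log K\cdot\log n)$.

The scales are distinct powers of two, so the sizes sum to $O(n^\omega)$. The $k_j$ grow geometrically until they reach $\log n$, so the depths sum to $O(\log^2n)$.

At scale $K=n$ we have $b=1$. Apply Claim 3.2 once more with $L=2n$, in size $O(n^2\log^3n)=O(n^\omega)$ and depth $O(\log^2 n)$. The Cayley–Hamilton theorem and uniqueness in (1) imply
$$\det(xI-B)=x^n-\sum_{j<n}F_jx^j\qquad\text{over }\Lambda_{2n}.$$
The left side has degree at most $n$ in $z$, so we know it exactly. Setting $z=1$ gives $\det(xI-A)$, and hence $\det A$.

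The argument is valid over the polynomial ring in the entries of $A$, so the circuit computes $\det A$ as a formal polynomial. Its partial derivatives are the entries of the adjugate, and Lemma 2.2 completes the proof. ∎

## 4 Determinants of Polynomial Matrices

We turn to matrices whose entries already contain variables.

**Theorem 1.2 (restated).** *For fixed $r$, over a finite field or a field of characteristic zero, the determinant of an $n\times n$ matrix $B$ with degrees at most $d_1,\dots,d_r$ can be computed w.h.p. in $\widetilde O((n^\omega+n^r)\,d_1\cdots d_r)$ field operations.*

An extra variable $z$ would now be too expensive, so we use random projections instead. The first lemma takes the place of the hitting set lemma. Its perturbation argument goes back to Flanders [Fla62].

**Lemma 4.1.** *Let $B\in\mathbb F[x]^{n\times n}$ have degree at most $d$, where $d\ge1$, and suppose that $\det B(a)\ne0$ for some $a\in\mathbb F$. Let $K\ge\lfloor nd/b\rfloor+d$. Draw the entries of an $n\times b$ matrix $V$ independently and uniformly from a finite set $\Sigma\subseteq\mathbb F$. With probability at least $1-nd/|\Sigma|$, there are polynomial matrices $Y$ and $D$ of degree at most $K$, with $D$ nonsingular of size $b\times b$, such that $BY=VD$.*

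*Proof.* First suppose that the coefficient of $x^d$ in $B$ is invertible. Every class in $\mathcal M=\mathbb F[x]^n/B\,\mathbb F[x]^n$ then has a unique representative of degree less than $d$. Thus $\dim_{\mathbb F}\mathcal M=nd$.

Let $k=\lfloor nd/b\rfloor$, and consider the $\mathbb F$-linear map
$$\phi_V:\{p\in\mathbb F[x]^b:\deg p\le k\}\to\mathcal M,\qquad p\mapsto Vp.$$
Its matrix is linear in $V$. Let $\kappa\le nd$ be its rank when the entries of $V$ are indeterminates. By Schwartz–Zippel, the random $V$ gives rank $\kappa$ with the stated probability. Assume that it does.

The domain has dimension $b(k+1)>nd$, so the kernel contains a vector $p$ with some coordinate $p_l\ne0$. We claim that
$$\phi_W(p)\in\operatorname{im}\phi_V\qquad\text{for every }W\in\mathbb F^{n\times b}.\tag{3}$$
Choose $q_1,\dots,q_\kappa$ whose images form a basis of $\operatorname{im}\phi_V$. If (3) fails for $W$, then the vectors
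$$\phi_{V+tW}(q_1),\ \dots,\ \phi_{V+tW}(q_\kappa),\ \phi_W(p)$$
are independent at $t=0$, and hence over $\mathbb F(t)$. The last one equals $t^{-1}\phi_{V+tW}(p)$. So $\phi_{V+tW}$ has rank greater than $\kappa$, a contradiction.

Apply (3) to matrices $W$ supported on column $l$. It shows that $p_lw\in\operatorname{im}\phi_V$ for every constant vector $w$. Every element of $\mathcal M$ has the form $\sum_{i<d}x^iw_i$ with constant $w_i$. Therefore every element of $p_l\mathcal M$ equals $Vq$ for some $q$ of degree less than $k+d$.

Divide $x^K=gp_l+g'$, with $\deg g'<\deg p_l\le k$. For column $v_j$ of $V$, we get
$$x^Kv_j=p_l(gv_j)+g'v_j=V\tilde q_j\quad\text{in }\mathcal M,\qquad\text{for some }\tilde q_j\text{ of degree less than }K.$$
Let $D=x^KI-[\tilde q_1,\dots,\tilde q_b]$. Then $D$ is nonsingular, and $VD=BY$ for a polynomial matrix $Y$. Since the leading coefficient of $B$ is invertible, $\deg Y\le K-d$.

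For general $B$, apply this to $x^dB(a+1/x)$, whose leading coefficient is $B(a)$. In the resulting identity, substitute $1/(x-a)$ for $x$ and multiply by $(x-a)^K$. ∎

For constant $n\times b$ matrices $U,V$, call $(B,U,V)$ *$K$-good* if the conclusion of Lemma 4.1 holds for both $(B,V)$ and $(B^\top,U)$. A good projection can be recovered from little data.

**Lemma 4.2.** *Let $B$ be nonsingular, let $(B,U,V)$ be $K$-good, and put $T=U^\top B^{-1}V$. Let $\Pi\in\mathbb F[x]$ have degree $2K+1$ and be coprime to $\det B$. Given only $\Pi$ and $P=T\bmod\Pi$, we can compute in $\widetilde O(b^\omega K)$ operations polynomial matrices $N,Q$ of degree at most $K$ with $T=NQ^{-1}$. Moreover, $Q(a)$ is invertible whenever $B(a)$ is.*

*Proof.* Consider the following submodules of $\mathbb F[x]^{2b}$:
$$\mathcal L=\{(q,\nu):\nu\equiv Pq\pmod\Pi\},\qquad\mathcal L_0=\{(q,\nu):\nu=Tq\}.$$
We have $\mathcal L_0\subseteq\mathcal L$, and $\mathcal L_0$ has rank $b$. The columns of $\left(\begin{smallmatrix}I&0\\P&\Pi I\end{smallmatrix}\right)$ form a basis of $\mathcal L$. Compute a reduced basis by Lemma 2.3.

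Let $BY=VD$ and $B^\top Y'=UD'$ witness goodness. Then $D'^\top T=Y'^\top V$. If $(q,\nu)\in\mathcal L$ has degree at most $K$, the vector $D'^\top\nu-Y'^\top Vq$ is divisible by $\Pi$ and has degree at most $2K$. It is therefore zero, and so $(q,\nu)\in\mathcal L_0$. Hence at most $b$ vectors of the reduced basis have degree at most $K$.

Conversely, the columns of $\left(\begin{smallmatrix}D\\U^\top Y\end{smallmatrix}\right)$ are $b$ independent elements of $\mathcal L$ of degree at most $K$. So exactly $b$ basis vectors have degree at most $K$. Write them as $\left(\begin{smallmatrix}Q\\N\end{smallmatrix}\right)$. Then $N=TQ$, and independence forces $Q$ to be nonsingular.

Every element of $\mathcal L_0$ is an $\mathbb F(x)$-combination of these $b$ vectors. They are part of a basis of $\mathcal L$, so the coefficients are polynomials. Applying this to the columns of $(\det B)\left(\begin{smallmatrix}I\\T\end{smallmatrix}\right)$ gives $(\det B)I=QQ'$ for a polynomial matrix $Q'$. This proves the last assertion. ∎

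A scalar projection reveals the irreducible factors of the determinant, but possibly not their multiplicities. The next definition lets us restore them.

**Definition 4.3** (ratio decomposition). Let $\mu\mid f$ be univariate polynomials over a field with the same irreducible factors, and let $\mu$ be monic. For rational $\rho$, let $\mu_\rho$ be the product of $g^a$ over the monic irreducible $g$ that have multiplicity $a>0$ in $\mu$ and $\rho a$ in $f$. The $\mu_\rho$ are pairwise coprime, and
$$\mu=\prod_\rho\mu_\rho,\qquad f=\operatorname{lc}(f)\prod_\rho\mu_\rho^{\,\rho}.$$
Here $\operatorname{lc}$ is the leading coefficient, and $g^{c/a}$ denotes the monic polynomial whose $a$-th power is $g^c$.

Over the fields of Lemma 2.4(2), such a power is computed in nearly linear time by rescaling the exponents in a squarefree decomposition. If $\deg f=N$, the $\mu_\rho$ can be computed from $\mu$ and $f$ in $\widetilde O(N^2)$ operations. Indeed, each of the two squarefree decompositions has $O(\sqrt N)$ nontrivial parts, and it suffices to take their pairwise gcds.

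*Proof of Theorem 1.2.* Put $\Delta=d_1\cdots d_r$, and order the variables so that $d_1\le\dots\le d_r$. Random elements are drawn from a set $\Sigma$ of size $(n\Delta)^c$, for a sufficiently large constant $c$. If $\mathbb F$ is too small, we work in an extension of logarithmic degree. Pad $B$ with an identity block so that $n\ge2$ is a power of two.

Write $x=x_1$ and $y=(x_2,\dots,x_r)$. Evaluate $B$ at a random point $(a,y^*)$, and output $0$ if the result is singular. That answer is correct w.h.p. Otherwise $B$ is nonsingular, and Lemma 2.3 handles $r=1$. We use induction for $r\ge2$.

Replace $B$ by $x^{d_1}B(a+1/x,y)$. The effect on the determinant is undone at the end by a reversal and a Taylor shift. Now $f=\det B$ has degree exactly $nd_1$ in $x$. Its leading coefficient $\ell(y)$ is a determinant in $r-1$ variables, which we compute recursively.

**Shrinking the projection.** Choose random $n\times n$ matrices $U,V$. For $b=n,n/2,\dots,1$, let $U_b,V_b$ consist of their first $b$ columns, and put
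$$T_b=U_b^\top B^{-1}V_b,\qquad K_i(b)=2nd_i/b.$$
For each $i$, independently choose a sequence of $4nd_i+1$ random points. Let $X_i(b)$ consist of the first $2K_i(b)+1$ of them, and let $X(b)=X_1(b)\times\dots\times X_r(b)$.

By Schwartz–Zippel, Lemma 4.1 and a union bound, the following hold w.h.p.:

- The points in each sequence are distinct, and $f$ has no zero on $X(1)$.
- For every $b$, every $i$, and every line of $X(1)$ in direction $i$, the restriction of $(B,U_b,V_b)$ to that line is $K_i(b)$-good.

We maintain the values of $T_b$ on $X(b)$. For $b=n$ there are $O(\Delta)$ points, so direct evaluation and inversion cost $\widetilde O(n^\omega\Delta)$.

To pass from $b$ to $b/2$, enlarge the sides of the grid one at a time. Consider a line of the current grid in direction $i$. We know $T_b$ at $2K_i(b)+1$ points of it, so interpolation gives $T_b$ modulo the polynomial $\Pi$ with these roots. Lemma 4.2 gives a fraction $NQ^{-1}$, which we evaluate on $X_i(b/2)$. This costs $\widetilde O(b^\omega K_i(b))$ per line. After all $r$ directions we know $T_b$ on $X(b/2)$, and $T_{b/2}$ is a submatrix of $T_b$.

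The whole round costs
$$\widetilde O\big(b^\omega|X(b/2)|\big)=\widetilde O\big(b^\omega(n/b)^r\Delta\big)\le\widetilde O\big((n^\omega+n^r)\Delta\big).$$
After $\log n$ rounds we know the scalar function $T_1=u^\top B^{-1}v$ on $X(1)$, where $u=U_1$ and $v=V_1$.

**Recovering the denominator.** Write $T_1=\nu_*/\mu_*$ with coprime $\nu_*,\mu_*\in\mathbb F[x,y]$. Then $\mu_*\mid f$. Let $\mu\in\mathbb F(y)[x]$ be $\mu_*$ made monic in $x$.

At each root $\xi$ of $f$ in the algebraic closure of $\mathbb F(y)$, the matrix $B^{-1}$ has a pole, because its determinant does. If $R_\xi\ne0$ is its leading Laurent coefficient, then $u^\top R_\xi v=0$ with probability at most $2/|\Sigma|$. So, w.h.p., $\mu$ and $f$ have the same irreducible factors over $\mathbb F(y)$. Let $(\mu_\rho)$ be their ratio decomposition.

For every monic divisor $g\in\mathbb F(y)[x]$ of $f$,
$$\ell g\in\mathbb F[x,y]\quad\text{and}\quad\deg_{x_i}(\ell g)\le nd_i\ \text{ for all }i.\tag{4}$$
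Indeed, Gauss's lemma gives $f=g_0h_0$ in $\mathbb F[x,y]$ with $g=g_0/\operatorname{lc}_x(g_0)$. Then $\ell g=\operatorname{lc}_x(h_0)\,g_0$.

Let $\mathcal Y=X_2(1)\times\dots\times X_r(1)$. Consider $\ell$, the resultant $\operatorname{Res}_x(\nu_*,\mu_*)$, and the resultants $\operatorname{Res}_x(\ell\mu_\rho,\ell\mu_{\rho'})$ of distinct nontrivial parts. These are nonzero polynomials in $y$. Their number and degrees are polynomial in $n\Delta$, and they do not depend on the grid. So, w.h.p., none of them has a zero on $\mathcal Y$.

For each $y\in\mathcal Y$, the reduced monic denominator of $T_1(\cdot,y)$ is then $\mu(\cdot,y)$. We find it by Lemma 4.2 with $b=1$ and a gcd. By (4), interpolation now gives $\ell\mu$. The cost is $\widetilde O(n^r\Delta)$.

**Recovering the multiplicities.** Fix $y^0=(a_2,\dots,a_r)\in\mathcal Y$, and compute $f(\cdot,y^0)$ by Lemma 2.3. By (4), the identities of Definition 4.3 can be specialized at every point of $\mathcal Y$, and the parts stay pairwise coprime. Hence the polynomials $\mu_\rho(\cdot,y^0)$ form the ratio decomposition of $\mu(\cdot,y^0)$ and $f(\cdot,y^0)$. We compute them in $\widetilde O((nd_1)^2)\le\widetilde O(n^2\Delta)$ operations.

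Substitute $x_i=a_i+t^{m_i}$ for $i\ge2$, where $m_i=\prod_{2\le j<i}(nd_j+1)$, and put $L=m_{r+1}$. On polynomials with the degree bounds in (4), this substitution is injective and gives $t$-degree less than $L$. It is applied and undone by Taylor shifts and reindexing. It also sends $\ell$ to a unit of $\mathbb F[[t]]$.

We can therefore compute the image of $\mu$ modulo $t^L$ and lift its factorization at $t=0$. By uniqueness in Lemma 2.4(3), the lifted factors are the images of the $\mu_\rho$. Multiplying by the image of $\ell$ and undoing the substitution gives each polynomial $\ell\mu_\rho$ exactly.

Finally, evaluate these polynomials on $\mathcal Y$, form
$$f(\cdot,y)=\ell(y)\prod_\rho\mu_\rho(\cdot,y)^\rho\qquad(y\in\mathcal Y),$$
and interpolate $f$. The $x$-degrees of the $\mu_\rho$ sum to at most $nd_1$, so the lifting and these last operations cost $\widetilde O(n^r\Delta)$. ∎

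## 5 Characteristic Polynomials of Integer Matrices

Over the integers, primes take the place of evaluation points.

**Theorem 1.3 (restated).** *The characteristic polynomial of an $n\times n$ matrix of $\beta$-bit integers can be computed w.h.p. in $\widetilde O(n^\omega\beta)$ bit operations.*

*Proof.* Pad the matrix $A$ with zeros so that $n\ge2$ is a power of two, and let $f=\det(xI-A)$. Let $\sigma=(n\beta)^c$ for a sufficiently large constant $c$. Choose $n\times n$ matrices $U,V$ with random entries in $\{1,\dots,\sigma\}$. Independently choose $\widetilde O(n\beta)$ random primes in $(\sigma,2\sigma]$, enough for the Chinese remaindering below. They are distinct w.h.p.

**Shrinking the projection.** For $b=n,n/2,\dots,1$, let $U_b,V_b$ be as in Section 4, and put $K=2n/b$. By Lemma 4.1 with $d=1$ and $a=0$, w.h.p. the triple $(I-xA,U_b,V_b)$ is $K$-good modulo every chosen prime, for every $b$.

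Write
$$T_b=U_b^\top(I-xA)^{-1}V_b=\sum_{i\ge0}S_ix^i,\qquad S_i=U_b^\top A^iV_b.$$
We maintain the exact integer matrices $S_0,\dots,S_{2K}$. For $b=n$, they take $O(1)$ matrix products on integers of $\widetilde O(\beta)$ bits.

The entries of $S_i$ have absolute value at most $n\sigma^2(n2^\beta)^i$. Hence $S_0,\dots,S_{4K}$ are determined by their residues modulo $\widetilde O(K\beta)$ of the primes. Modulo each of these, apply Lemma 4.2 with $\Pi=x^{2K+1}$. The matrix $Q(0)$ is invertible, so Newton iteration expands $NQ^{-1}$ through degree $4K$ in $\widetilde O(b^\omega K)$ operations. Chinese remaindering recovers $S_0,\dots,S_{4K}$, whose submatrices are the data for $b/2$.

Including the reductions and the remaindering, the round costs
$$\widetilde O(K\beta\cdot b^\omega K)=\widetilde O(n^2b^{\omega-2}\beta)\le\widetilde O(n^\omega\beta).$$

**Recovering the denominator.** With $u=U_1$ and $v=V_1$, write
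$$u^\top(xI-A)^{-1}v=x^{-1}T_1(1/x)=\nu/\mu$$
in lowest terms over $\mathbb Q$, with $\mu$ monic. Then $\mu\mid f$. The argument about poles in Section 4 shows that, w.h.p., $\mu$ and $f$ have the same irreducible factors. Let $(\mu_\rho)$ be their ratio decomposition.

Every monic divisor of $f$ over $\mathbb Q$ has integer coefficients. Their absolute values are at most $(1+n2^\beta)^n$, because the eigenvalues have absolute value at most $n2^\beta$. The identity $\nu=\mu\sum_iS_ix^{-i-1}$ shows that $\nu$ also has integer coefficients of $\widetilde O(n\beta)$ bits.

It follows that $\operatorname{Res}(\nu,\mu)$ and the pairwise resultants of the nontrivial $\mu_\rho$ are nonzero integers of $\widetilde O(n^2\beta)$ bits. There are $O(n^2)$ of them, so w.h.p. no chosen prime divides any of them. Modulo each prime, Lemma 4.2 and a gcd then give $\mu$ in $\widetilde O(n)$ operations. Chinese remaindering gives $\mu$ over $\mathbb Z$.

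**Recovering the multiplicities.** For one chosen prime $p$, compute $f\bmod p$ by Theorem 1.1. The $\mu_\rho$ remain pairwise coprime modulo $p$. Their residues therefore form the ratio decomposition of $\mu\bmod p$ and $f\bmod p$, which we compute in $\widetilde O(n^2)$ operations.

Hensel lifting to a modulus greater than $2(1+n2^\beta)^n$ recovers the $\mu_\rho$ over $\mathbb Z$. Compute $\prod_\rho\mu_\rho^{\,\rho}$ modulo each prime, and recover $f$ by Chinese remaindering. The last two stages take $\widetilde O(n^\omega+n^2\beta)$ bit operations. ∎

## 6 Single-Pair All-Hops Distances

We return to the problem of [VXXZ24]. Loops are allowed, and $M\ge1$.

**Theorem 1.4 (restated).** *For fixed $k$ and $H\ge n$, all tuples $(|P|,w_1(P),\dots,w_k(P))$ attained by $s$–$t$ walks $P$ with at most $H$ hops can be computed w.h.p. in $\widetilde O(M^k(n^\omega+H^{k+1}))$ time.*

*Proof.* Define an $n\times n$ matrix $W$ by
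$$W_{uv}=\prod_{j=1}^ky_j^{\,w_j(u,v)+M}$$
for each edge $(u,v)$, and $W_{uv}=0$ otherwise. Let $B=I-xW$. In the power series
$$(B^{-1})_{st}=\sum_{h\ge0}x^h(W^h)_{st},$$
the coefficient of $x^h\prod_jy_j^{\,c_j+hM}$ is the number of $s$–$t$ walks with $h$ hops and weights $c_1,\dots,c_k$.

For $h\le H$ there are $O(M^kH^{k+1})$ such coefficients. Each nonzero one is at most $n^H$, and so has at most $H\log n$ prime factors. Choose a random prime $p\in(\sigma,2\sigma]$, where $\sigma$ is a sufficiently large polynomial in $MH$. W.h.p., all the nonzero coefficients stay nonzero modulo $p$.

By Cramer's rule, $(B^{-1})_{st}$ is a cofactor of $B$ divided by $\det B$. Compute both over $\mathbb F_p$ by Theorem 1.2, with $r=k+1$ and degrees $1,2M,\dots,2M$. This takes $\widetilde O(M^k(n^\omega+n^{k+1}))$ time.

Since $\det B\equiv1\pmod x$, Newton iteration expands the quotient modulo $x^{H+1}$ and all $y_j^{2MH+1}$ in $\widetilde O(M^kH^{k+1})$ time. No term with $h\le H$ is lost in this truncation. The nonzero coefficients give the required set.

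For $k=1$ and $H=n$, the least weight listed for each $h$ is $d_h(s,t)$, and prefix minima give $d_{\le h}(s,t)$. ∎

## A Weighted Exact Matching

We combine Theorem 1.2 with the standard Pfaffian formulation [CGM92].

*Proof of Corollary 1.5.* Assume that $n$ is even and $M\ge1$. Let $p$ be an odd prime whose size is a sufficiently large polynomial in $nM$. For every edge $e=\{u,v\}$ with $u<v$, choose a random $\xi_e\in\mathbb F_p$ and set
$$B_{uv}=-B_{vu}=\xi_e\,x^{[e\text{ is red}]}\,y^{w(e)}.$$
All other entries are zero.

As a polynomial in the $\xi_e$, the coefficient of $x^jy^c$ in $\operatorname{Pf}B$ has one distinct monomial of degree $n/2$ for each perfect matching with $j$ red edges and weight $c$. By Schwartz–Zippel and a union bound, w.h.p. the support of $\operatorname{Pf}B$ is exactly the required list.

Theorem 1.2 computes $\det B=(\operatorname{Pf}B)^2$ in $\widetilde O(Mn^\omega)$ time. If it is zero, output the empty list. Otherwise substitute $x=t$ and $y=t^{n+1}$, which keeps the monomials distinct. Write the result as $\lambda t^{2m}g(t)$ with $g(0)=1$.

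Since $p$ is odd, Newton iteration finds the square root of $g$ with constant term $1$ in $\widetilde O(Mn^2)$ time. Multiplying it by $t^m$ and undoing the substitution gives $\operatorname{Pf}B$ up to a nonzero scalar, and hence its support. ∎
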